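\documentclass[a4paper,10pt,oneside,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tn}[1]{{|\!|\!|}#1{|\!|\!|}}
\newcommand{\rd}{\mathsf{r}}
\newcommand{\ch}{\mathsf{c}}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Stable Anti-Dynamos and Mixing of Currents]{Stable Anti-Dynamos and Exponential Mixing of Passive Vectors and Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

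\begin{document}

\begin{abstract}
We study exact fields of $p$-vectors on $\T^d$, $1\le p\le d-2$, carried by a smooth incompressible random flow. We prove that some flow contracts a negative Sobolev norm of all such fields, exponentially in mean square, if and only if $d\ne 2p+1$. The exceptional degree is the one in which helicity is defined. The contraction is uniform in the resistivity and survives all small perturbations of the velocity. In particular, in every dimension $d\ge4$ there is an open set of chaotic random flows which are not dynamos at any positive resistivity, so fast dynamo action is not generic in these dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $u$ be a divergence-free velocity on the torus $\T^d$, and let a field $B$ of $p$-vectors evolve by
\begin{equation}\label{eq:ind}
\begin{cases}
\partial_tB+(u\cdot\nabla)B-(Du)B=\kappa\Delta B,\\
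\Div B=0,
\end{cases}
\end{equation}
where $\kappa\ge0$ and the matrix $Du$ acts on $p$-vectors as a derivation. The equation has two classical readings.

\begin{description}
\item[Kinematic Dynamo] for $p=1$, $B$ is a magnetic field and $\kappa$ is the resistivity. The flow is a \emph{fast dynamo} if the energy can grow exponentially, at a rate bounded away from zero as $\kappa\to0$ \cite{AK,CG}.
\item[Transport of Forms and Currents] $B$ is a closed $p$-current, or equivalently a closed $(d-p)$-form \cite{Arnold,BDR}. The degrees $p=0$ and $p=d-1$ describe a passive scalar and its gradient, and $p=d-2$ a passive vorticity.
\end{description}

A smooth fast dynamo must be chaotic, by a theorem of Klapper and Young \cite{KY}. Whether typical chaotic flows are fast dynamos is a long-standing question \cite[Section 4.1.2]{CG}: stretching amplifies the field, but folding brings opposite orientations together. In three dimensions there has been decisive recent progress. Smooth fast dynamos on $\T^3$ were constructed by Rowan \cite{Rowan} in the random case and by Coti Zelati, Sorella and Villringer \cite{CSV} in the steady case. Benaroya, Enciso and Peralta-Salas \cite{BEP} proved that generic volume-preserving Anosov flows on $3$-manifolds are fast dynamos. Rowan \cite{Rowan} asks for a general theory in which a non-degeneracy condition on a random flow implies fast dynamo action.

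Such a theory exists for the mixing of scalars, and it is insensitive to the dimension. In particular, Bedrossian, Flynn and Punshon-Smith \cite{BFP} give general criteria for exponential decay from $H^{-s}$ to $H^{-s}$, with no loss of derivatives; see also DeWitt and Dolgopyat \cite{DD} and, for stability, Agresti, Cooperman and Flynn \cite{ACF}. Scalars conserve the $L^2$ norm, so any growth of frequencies can be exploited by taking $s$ small. For \eqref{eq:ind}, the growth of frequencies has to outrun the exponential growth of amplitudes.

We determine the dimensions and degrees in which it can do so.

\begin{theorem}[Informal version of Theorem \ref{thm:main}]\label{thm:intro}
Let $1\le p\le d-2$. The following are equivalent.
\begin{enumerate}
\item $d\neq 2p+1$.
\item There are $s\in\R$ and a smooth incompressible random flow on $\T^d$, renewed independently at integer times, such that all mean-zero solutions of \eqref{eq:ind} satisfy
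\[
\E\|B(n)\|_{\dot H^{-s}}^2\le 2^{-n}\|B(0)\|_{\dot H^{-s}}^2\qquad\text{for all }\kappa\ge0,\ n\in\mathbb N.
\]
\end{enumerate}
When $d\ne2p+1$, the estimate holds on an open set of random flows. These flows have a positive Lyapunov exponent, and for each $\kappa>0$ the energy of mean-zero solutions decays almost surely, at a rate bounded below independently of $\kappa$.
\end{theorem}

\begin{remark}
For $p=1$ the theorem applies in every dimension $d\ge4$, with $s=1/2$. The open set contains laws of full support. Thus the genericity question for random flows has a negative answer in all these dimensions: no condition that can be achieved by a small perturbation implies dynamo action. We do not decide the question for $d=3$, where we prove only that this type of decay is impossible.
\end{remark}

The proof follows the mean energy in Fourier space. The basic flow is a chain of $d-1$ shears, which expands $d-1$ directions by a large factor and compresses the remaining one. When $2p+1<d$, it lowers negative Sobolev norms of high-frequency fields. The main difficulty lies in the low frequencies, where dynamo action can take place whatever happens at small scales. We split the contraction into two steps. One flow has arbitrarily small norm from $\dot H^{-s}$ into a \emph{weaker} space. A second flow, spread over many scales, recovers the lost derivatives at a bounded cost, up to an arbitrarily small remainder. The degrees $2p+1>d$ follow by reversing time and using the helicity pairing.

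The use of a negative Sobolev norm as a mean-square Lyapunov functional in the presence of stretching is due to Bagnara, Grotto and Maurelli \cite{BGM}. They obtain a gain of derivatives for vector fields in rough Gaussian flows on $\R^d$, after the scalar result of \cite{GGM}. Our second step is an estimate of this kind, proved here for smooth non-Gaussian flows. Random phases are a standard device in this subject \cite{Pie,GB,Rowan}. Shears with tent-shaped profiles were used for mixing by Elgindi, Liss and Mattingly \cite{ELM}. Navarro-Fern\'andez \cite{NF} composed three of them on $\T^3$ to obtain two expanding directions, and exploited the resulting asymmetry under time reversal at $\kappa=0$.

The role of the dimension has been studied in the physics literature. For smooth, isotropic, white-in-time Gaussian flows, Gruzinov, Cowley and Sudan \cite{GCS} found growth of the mean energy precisely for $3\le d\le8$; see also Arponen and Horvai \cite{AH}. Theorem \ref{thm:intro} shows that the threshold $8$ is special to that model. Dynamos for currents of higher degree are considered in \cite{DFLM}. We know of no earlier proof that an open set of smooth flows on a torus damps all mean-zero solutions uniformly in $\kappa$, in any degree $1\le p\le d-2$.

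Section \ref{sec:heur} explains the threshold and is not used in the proofs. Section \ref{sec:set} contains the setting and the precise statement. The two steps are carried out in Sections \ref{sec:chain} and \ref{sec:reg}, and combined in Section \ref{sec:mix}. Section \ref{sec:obs} treats $d=2p+1$. Three auxiliary lemmas are proved in the Appendix.

\subsection{Notation}
The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure, and $\mathrm e_\xi(x)=e^{i\xi\cdot x}$. Fields take values in $\Lambda^p\mathbb C^d$. We write $\iota_\xi$ for contraction with $\xi$, so that $\Div(v\mathrm e_\xi)=i(\iota_\xi v)\mathrm e_\xi$. For $\xi\ne0$ let $Z_\xi=\ker\iota_\xi=\Lambda^p(\xi^\perp)$. A field is \emph{exact} if $\widehat B(0)=0$ and $\widehat B(\xi)\in Z_\xi$ for all $\xi\neq0$. The space $\dot H^m$ consists of the exact fields with
\[
\|B\|_m^2=\sum_{\xi\neq0}|\xi|^{2m}|\widehat B(\xi)|^2<\infty .
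\]
The zero frequency is omitted from all sums over frequencies in $\R^d$. Constants in $\lesssim$ depend only on $d$ and on the Sobolev exponents, unless stated otherwise.

\section{Heuristic Derivation for Linear Deformations}\label{sec:heur}

A matrix $M\in SL_d(\R)$ sends a wave with frequency $\xi$ and amplitude $v$ to one with frequency $M^{-\top}\xi$ and amplitude $\Lambda^pMv$. For unit $\xi$ and $v$, the squared $\dot H^{-\sigma/2}$ norm is multiplied by $|\Lambda^pMv|^2|M^{-\top}\xi|^{-\sigma}$.

Take $M=\operatorname{diag}(L,\dots,L,L^{1-d})$ with $L$ large, and $\xi$ uniform on the sphere. The first factor is at most $L^{2p}$. The new frequency is typically of size $L^{d-1}$, but it drops to $L^{-1}$ with probability about $L^{-d}$. Up to logarithms, the second factor therefore has mean $L^{-\beta(\sigma)}$, where
\begin{equation}\label{eq:beta}
\beta(\sigma)=\min\{(d-1)\sigma,\ d-\sigma\}.
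\end{equation}
The maximum of $\beta$ is $\beta(1)=d-1$. We thus expect a contraction when $2p<d-1$, with magnetic fields in three dimensions exactly on the borderline.

A flow on the torus cannot be linear at the scale of the torus, so this computation gives no information on the lowest frequencies. Most of the work below concerns them.

\section{Rigorous Setting and Main Result}\label{sec:set}

\subsection{Random flows}
A \emph{block} is a random divergence-free field $U$ on $[0,1]\times\T^d$ which almost surely belongs to $L^1_tC^k_x$ for every $k$. We set
\[
\tn U=\int_0^1\|U(t)\|_{C^{2d+2}}\,dt.
\]
Place independent copies of $U$ on the intervals $[n-1,n]$. We denote by $\Phi_n$ the flow map, and by $S_n^\kappa$ the solution operator of \eqref{eq:ind}, from time $0$ to time $n$. For $\kappa=0$ this is the push-forward by $\Phi_n$, where
\[
\Phi_*B=(\Lambda^pD\Phi\,B)\circ\Phi^{-1}.
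\]
Volume-preserving push-forwards commute with $\Div$, and $S_n^\kappa$ preserves exactness. We need the following pathwise bounds.

\begin{lemma}\label{lem:energy}
There is $C=C(d)$ such that
\begin{align}
\|S_1^\kappa\|^2_{\dot H^m\to\dot H^m}&\le e^{C\tn U-2\kappa}, && |m|\le d,\ \kappa\ge0,\label{eq:en1}\\
\|S_1^\kappa\|^2_{\dot H^m\to\dot H^{m+d}}&\le C\kappa^{-d}e^{C\tn U}, && m\in\{-d,0\},\ \kappa>0.\label{eq:en2}
\end{align}
\end{lemma}

\subsection{The transfer kernel}
A \emph{stirring} is a block $u\in C_c^\infty((0,1)\times\T^d)$ whose law is invariant under spatial translations, and which is bounded in each $C^k_{t,x}$ by a deterministic constant. If $u,u'$ are stirrings, $uu'$ denotes $u$ followed by an independent copy of $u'$, with time rescaled to $[0,1]$.

Lift the time-one map of a stirring $u$ to $\R^d$ as $\Phi(x)=x+F(x)$, with $F$ periodic. In order to rescale later, we allow real frequencies. For $\xi\in\R^d$,
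\[
\Phi_*(v\mathrm e_\xi)=\sum_{\eta\in\xi+\Z^d}\widehat\Phi(\eta,\xi)v\,\mathrm e_\eta,\qquad
\widehat\Phi(\eta,\xi)=\int_{\T^d}e^{i(\xi\cdot x-\eta\cdot\Phi(x))}\Lambda^pD\Phi(x)\,dx ,
\]
whenever $\xi\ne0$ and $v\in Z_\xi$. Indeed
\begin{equation}\label{eq:pot}
v\mathrm e_\xi=\Div\big(-i|\xi|^{-2}(\xi\wedge v)\,\mathrm e_\xi\big),
\end{equation}
so the zero frequency does not occur and $\widehat\Phi(\eta,\xi)v\in Z_\eta$. For weights $W\ge0$ define
\[
t_u(\eta,\xi)=\sup_{v\in Z_\xi,\,|v|=1}\E|\widehat\Phi(\eta,\xi)v|^2,\qquad
P_uW(\xi)=\sum_{\eta\in\xi+\Z^d}t_u(\eta,\xi)W(\eta).
\]
Up to a dimensional factor, $t_u(\eta,\xi)$ equals $\E\|\widehat\Phi(\eta,\xi)|_{Z_\xi}\|^2$. We abbreviate
\[
W_\sigma(\xi)=|\xi|^{-\sigma}.
\]
Apply Parseval's identity to the push-forwards of $v\mathrm e_\xi$ and of its potential in \eqref{eq:pot}. This gives $P_uW_0\lesssim\sup\|\Lambda^pD\Phi\|^2$ and $P_uW_2\lesssim\sup\|\Lambda^{p+1}D\Phi\|^2\,W_2$. By H\"older's inequality,
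\begin{equation}\label{eq:basic}
P_uW_\sigma\le C_uW_\sigma\quad\text{on }\R^d\setminus\{0\},\qquad 0\le\sigma\le2.
\end{equation}

Translating $u$ by $y$ multiplies $\widehat\Phi(\eta,\xi)$ by $e^{i(\xi-\eta)\cdot y}$. Averaging over $y$ removes the cross terms between different input frequencies. Hence, if $B$ has frequencies in one coset of $\Z^d$ and $\widehat B(\xi)\in Z_\xi$,
\begin{equation}\label{eq:diag}
\E|\widehat{\Phi_*B}(\eta)|^2\le\sum_\xi t_u(\eta,\xi)|\widehat B(\xi)|^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:comp}
t_{uu'}(\eta,\xi)\le\sum_\zeta t_{u'}(\eta,\zeta)t_u(\zeta,\xi),\qquad P_{uu'}W\le P_uP_{u'}W.
\end{equation}
We shall describe stirrings through their time-one maps, which are finite compositions of flows of steady fields. A smooth time parametrization and an independent uniform translation are always understood. Neither affects $t_u$.

\subsection{Main result}

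\begin{hypothesis}\label{hp}
Let $1\le p\le d-2$ and $d\ne2p+1$. Put $q=\min\{p,d-1-p\}$, choose $\sigma\in\big(\frac{2q}{d-1},2\big)$, and set
\[
s=\frac\sigma2\quad\text{if }2p+1<d,\qquad s=\frac{d+2-\sigma}2\quad\text{if }2p+1>d.
\]
\end{hypothesis}

\begin{theorem}\label{thm:main}
Under Hypothesis \ref{hp} there are a stirring $u$ and constants $\eps_0,C>0$ such that the following hold for every block $U$ which can be coupled with $u$ so that
\begin{equation}\label{eq:nbhd}
\E\exp\big(\tn{U-u}/\eps_0\big)\le2 .
\end{equation}
\begin{itemize}
\item \textbf{Mixing:} for all $\kappa\ge0$, $n\ge1$ and $B\in\dot H^{-s}$,
\begin{equation}\label{eq:mix}
\E\|S_n^\kappa B\|_{-s}^2\le2^{-n}\|B\|_{-s}^2 .
\end{equation}
\item \textbf{Energy decay:} for all $\kappa>0$ and $n\ge2$,
\begin{equation}\label{eq:decay}
\E\|S_n^\kappa\|^2_{\dot H^0\to\dot H^0}\le C\kappa^{-2d}\,2^{-n}.
\end{equation}
Consequently $\limsup_n\frac1n\log\|S_n^\kappa\|_{\dot H^0\to\dot H^0}\le-\frac12\log2$ almost surely.
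\item \textbf{Chaos:} for all $n\ge1$,
\begin{equation}\label{eq:lyap}
\frac1n\,\E\int_{\T^d}\log\|D\Phi_n\|\,dx\ge\frac{\log2}{2(d-1)(p+s)} .
\end{equation}
\end{itemize}
If instead $p\ge1$ and $d=2p+1$, then for every $s\in\R$ there is $c>0$ such that every random smooth volume-preserving diffeomorphism $\Phi$ of $\T^d$ satisfies
\begin{equation}\label{eq:obs}
\sup_{\|B\|_{-s}=1}\E\|\Phi_*B\|_{-s}^2\ge c .
\end{equation}
\end{theorem}

\begin{remark}
By Fernique's theorem, \eqref{eq:nbhd} holds for $U=u+\eps g$, where $g$ is any smooth divergence-free Gaussian field and $\eps$ is small. In particular $g$ may be independent of $u$ and have full support. Since the range of $u$ is precompact for $\tn\cdot$, \eqref{eq:nbhd} also holds for some $U$ taking finitely many values.
\end{remark}

\begin{remark}
The mean of $B$ is conserved, so decay requires exactness. A nonzero mean produces no growth. Indeed, if $\bar B$ is constant and $S^{(j)}$ is the solution operator on $[j-1,j]$, then
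\[
S_n^\kappa\bar B-\bar B=\sum_{j=1}^nS^{(n)}\cdots S^{(j+1)}\big(S^{(j)}\bar B-\bar B\big).
\]
The fields in brackets are exact and bounded in mean square. By \eqref{eq:decay}, for $\kappa>0$ the mean energy of every divergence-free solution stays bounded.
\end{remark}

\section{Contraction with Loss of Derivatives}\label{sec:chain}

In this section and the next we assume
\begin{equation}\label{eq:range}
p\ge1,\qquad d\ge2p+2,\qquad \frac{2p}{d-1}<\sigma<2 .
\end{equation}
The function $\beta$ in \eqref{eq:beta} is larger than $2p$ throughout this interval.

\begin{proposition}\label{prop:loss}
There is $\sigma_1\in(\sigma,2)$ such that, for every $\eps>0$, some stirring $u$ satisfies $P_uW_{\sigma_1}\le\eps W_\sigma$ on $\Z^d\setminus\{0\}$.
\end{proposition}

\subsection{Reduction to averaged bounds}
A fixed preliminary flow spreads each frequency over a ball of comparable radius. It is constructed in the Appendix.

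\begin{lemma}\label{lem:rand}
There is a stirring $\rd$ with $t_\rd(\eta,\xi)\lesssim(1+|\xi|+|\eta|)^{-d}$ for all nonzero $\xi,\eta\in\R^d$ with $\eta-\xi\in\Z^d$.
\end{lemma}

Let $V\ge0$, $|\xi|\ge1$ and $\theta>0$. Summing over dyadic shells, we obtain the implication
\begin{equation}\label{eq:avg}
\sum_{\zeta\in\xi+\Z^d,\ |\zeta|\le R}V(\zeta)\le\eps R^{d-\theta}\ \text{ for all }R\ge|\xi|
\quad\Longrightarrow\quad P_\rd V(\xi)\lesssim\eps|\xi|^{-\theta}.
\end{equation}

\subsection{A chain of shears}
Fix an integer $K\ge1$ and a real $L\ge\max\{K,2\}$, and put $A=L/K$. These will be the wavenumber, the gradient and the displacement of the shears.

Let $G$ be a random matrix such that the entries of $G-\Id$ are independent and uniform on $K^{-1}\Z\cap[-\frac1{2d},\frac1{2d}]$. Then $\|G-\Id\|\le1/2$. Let $g_1,\dots,g_d$ be its columns and $g_1^*,\dots,g_d^*$ the dual basis. We write $\xi^j=g_j^*\cdot\xi$ for the coordinates of $G^{-1}\xi$.

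Let $\psi$ be a smooth function on $\T$ with $|\psi'|\le1$, such that $\psi'=1$ on one arc, $\psi'=-1$ on another, and the complement of the two arcs has measure at most $L^{-d}$. Let $\tau_1,\dots,\tau_{d-1}$ be uniform on $[1,2]$, independent of each other and of $G$. The stirring $\ch=\ch_{K,L}$ has time-one map
\begin{equation}\label{eq:chain}
\Phi(x)=x+A\sum_{j=1}^{d-1}\tau_j\,\psi(Kg_{j+1}\cdot x)\,g_j^* .
\end{equation}
This is well defined on $\T^d$ because $Kg_{j+1}\in\Z^d$. The $j$-th summand is a divergence-free shear which changes only the coordinate $g_j\cdot x$. Applying these shears in the order $j=1,\dots,d-1$ gives \eqref{eq:chain}.

For $m\in\Z$ and $\lambda\in\R$, let $a_m(\lambda)$ and $b_m(\lambda)$ be the Fourier coefficients of $e^{-i\lambda\psi}$ and of $\psi'e^{-i\lambda\psi}$. Both sequences have $\ell^2$ norm at most $1$. The next lemma is also proved in the Appendix.

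\begin{lemma}\label{lem:1d}
We have $b_0(\lambda)=0$ and
\begin{equation}\label{eq:H-1}
\sum_m\frac{|a_m(\lambda)|^2}{1+m^2}\lesssim\frac1{(1+|\lambda|)^2}+L^{-d},\qquad
\sum_{m\neq0}\frac{|b_m(\lambda)|^2}{m^2}\lesssim\frac1{(1+|\lambda|)^2}.
\end{equation}
If $\tau$ is uniform on $[1,2]$ and $\mathcal M\subset\Z$ is finite, then
\begin{equation}\label{eq:window}
\E\sum_{m\in\mathcal M}\big(|a_m(\tau\lambda)|^2+|b_m(\tau\lambda)|^2\big)\lesssim\min\Big\{1,\frac{\#\mathcal M}{|\lambda|}+L^{-d}\Big\}.
\end{equation}
\end{lemma}

Each summand of \eqref{eq:chain} has a derivative of rank at most one. The $p\times p$ minors of $D\Phi$ are therefore affine in each of the numbers $L\tau_j\psi'(Kg_{j+1}\cdot x)$, and
\[
\Lambda^pD\Phi=\sum_{J}E_J\prod_{j\in J}L\tau_j\psi'(Kg_{j+1}\cdot x),\qquad\|E_J\|\lesssim1 .
\]
Here $E_J$ depends only on $G$, and $J$ runs over the subsets of $\{1,\dots,d-1\}$ with at most $p$ elements. In particular $P_\ch W_0\lesssim L^{2p}$.

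In the integral defining $\widehat\Phi$, expand each factor in a Fourier series in the variable $Kg_{j+1}\cdot x$. We find that $\widehat\Phi(\eta,\xi)$ vanishes unless
\begin{equation}\label{eq:jump}
\eta^1=\xi^1,\qquad\eta^{j+1}=\xi^{j+1}+Km_j,\quad m_j\in\Z,\quad 1\le j\le d-1,
\end{equation}
and that in this case
\begin{equation}\label{eq:amp}
\|\widehat\Phi(\eta,\xi)\|^2\lesssim\sum_J\ \prod_{j\in J}L^2|b_{m_j}(A\tau_j\eta^j)|^2\prod_{j\notin J}|a_{m_j}(A\tau_j\eta^j)|^2 .
\end{equation}

\subsection{High frequencies}

\begin{lemma}\label{lem:high}
Let $\Gamma$ be a coset of $\Z^d$ in $\R^d$, let $R\ge K$ and $\theta\in(0,2)$. Then
\[
\sum_{\xi\in\Gamma,\,|\xi|\le R}\ \sum_{\eta\in\Gamma,\,|\eta|\ge1}t_\ch(\eta,\xi)|\eta|^{-\theta}
\lesssim L^{2p}(\log L)^d\min\{R,L\}^{-\beta(\theta)}R^{d-\theta}.
\]
\end{lemma}

\begin{proof}
Put $H=\min\{R,L\}$ and $h=R/H=\max\{1,R/L\}$. For $\rho\ge1$ let $\mathcal N(\rho)$ be the sum of $t_\ch(\eta,\xi)$ over $\xi,\eta\in\Gamma$ with $|\xi|\le R$ and $|\eta|\le\rho$. We claim that
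\begin{equation}\label{eq:N}
\mathcal N(\rho)\lesssim L^{2p}(\log L)^{d-1}\min\{\rho^d,\ \rho h^{d-1},\ R^d\}.
\end{equation}
The third bound follows from $P_\ch W_0\lesssim L^{2p}$. It is the smallest of the three when $\rho\ge hH^d$, so we may assume $\rho\le hL^d$.

Fix $G$ and $\eta$ with $|\eta|\le\rho$. By \eqref{eq:jump}, the condition $|\xi|\le R$ confines each $m_j$ to a set of $O(R/K)$ integers. Using \eqref{eq:amp}, \eqref{eq:window} and the independence of the $\tau_j$,
\begin{align*}
\sum_{|\xi|\le R}\E_\tau\|\widehat\Phi(\eta,\xi)\|^2
&\lesssim L^{2p}\prod_{j=1}^{d-1}\min\Big\{1,\frac R{L|\eta^j|}+L^{-d}\Big\}\\
&\lesssim L^{2p}\prod_{j=1}^{d-1}\Big(1+\frac{|\eta^j|}h\Big)^{-1}.
\end{align*}
Since $h\ge1$, the last product varies by a bounded factor on unit cubes, and its sum over $\eta$ can be compared with an integral. The sum is $O(\rho^d)$, and also $O(\rho\,(h\log L)^{d-1})$. Averaging in $G$ proves \eqref{eq:N}.

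It remains to sum $\rho^{-\theta}\min\{\rho^d,\rho h^{d-1},R^d\}$ over dyadic $\rho\ge1$. These terms increase geometrically up to $\rho=h$ and decrease geometrically from $\rho=hH^d$ on. They are monotone on the $O(\log L)$ scales in between. Their values at the two breakpoints are $R^{d-\theta}H^{-(d-\theta)}$ and $R^{d-\theta}H^{-(d-1)\theta}$, which gives the result.
\end{proof}

\subsection{Low frequencies}
Here we use the identity $b_0=0$: a shear cannot amplify a mode without shifting its frequency by a nonzero multiple of $Kg_{j+1}$.

\begin{lemma}\label{lem:low}
If $A\ge4$, $\xi\in\Z^d$ and $0<|\xi|\le K/A$, then $P_\ch W_2(\xi)\lesssim A^{-1}|\xi|^{-2}$.
\end{lemma}

\begin{proof}
Let $\chi(z)=(1+A|z|)^{-2}$. Every nonzero $\eta\in\Z^d$ satisfies $|\eta|^{-2}\lesssim A^2\chi(\eta^d)$.

Fix $G$, the $\tau_j$ and $J$. For functions $f\geq0$ on $\R$ set
\[
Q_jf(z)=\begin{cases}
\sum_mL^2|b_m(A\tau_jz)|^2f(\xi^{j+1}+Km),& j\in J,\\[2pt]
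\sum_m|a_m(A\tau_jz)|^2f(\xi^{j+1}+Km),& j\notin J.
\end{cases}
\]
Multiply the $J$-th term of \eqref{eq:amp} by $\chi(\eta^d)$ and sum over $\eta$. By \eqref{eq:jump}, the result is at most $(Q_1\cdots Q_{d-1}\chi)(\xi^1)$.

We have $|\xi^{j+1}|\le2|\xi|\le K/2$. Hence, for $m\ne0$,
\[
\chi(\xi^{j+1}+Km)\lesssim L^{-2}m^{-2}\lesssim\chi(\xi^{j+1})\,m^{-2}.
\]
Lemma \ref{lem:1d} now gives
\[
Q_j\chi\lesssim\chi\quad(j\in J),\qquad Q_j\chi\lesssim\chi(\xi^{j+1})\,\chi+L^{-d}\quad(j\notin J).
\]
Moreover $Q_j1\le L^2$ for $j\in J$, and $Q_j1=1$ otherwise. Iterating,
\[
(Q_1\cdots Q_{d-1}\chi)(\xi^1)\lesssim\chi(\xi^1)\prod_{j\notin J}\chi(\xi^{j+1})+L^{2p-d}.
\]
At least $d-1-p\ge2$ indices lie outside $J$, and $A^2L^{2p-d}\le K^{-2}\le A^{-2}|\xi|^{-2}$. Therefore
\begin{equation}\label{eq:three}
P_\ch W_2(\xi)\lesssim A^2\sum_{i<j<k}\E\big[\chi(\xi^i)\chi(\xi^j)\chi(\xi^k)\big]+A^{-2}|\xi|^{-2}.
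\end{equation}

We claim that $G^{-1}\xi$ falls in any given cube of side $1/A$ with probability $O((A|\xi|)^{-d})$. Let $\zeta$ be a value of $G^{-1}\xi$ in the cube, if there is one, and choose $l$ with $|\zeta_l|\gtrsim|\xi|$. Whenever $G^{-1}\xi$ is in the cube, $|G\zeta-\xi|\lesssim1/A$. Given the other columns, this confines $g_l$ to a ball of radius $O(1/(A|\xi|))$. As $1/(A|\xi|)\ge1/K$, such a ball has probability $O((A|\xi|)^{-d})$, which proves the claim.

Now sum over a grid of such cubes covering $\{|\zeta|\le2|\xi|\}$. In each of the three coordinates carrying a factor $\chi$, the suprema of $\chi$ have a bounded sum. Each other coordinate contributes $O(A|\xi|)$. Every expectation in \eqref{eq:three} is thus $O((A|\xi|)^{-3})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loss}]
Choose $\delta\in(0,1)$, and then $\sigma_1\in(\max\{\sigma,1\},2)$, with
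\[
(2p+d)\delta<\beta(\sigma)-2p,\qquad 8p(2-\sigma_1)\le\delta.
\]
Take $K$ large, $A=K^\delta$, $L=K^{1+\delta}$, and put $V=P_\ch W_{\sigma_1}$ on $\Z^d\setminus\{0\}$. For $|\xi|\le K/A$, Lemma \ref{lem:low} and H\"older's inequality give
\[
V(\xi)\lesssim(A^{-1}|\xi|^{-2})^{\sigma_1/2}(L^{2p})^{1-\sigma_1/2}\le K^{-\delta/4}|\xi|^{-\sigma}.
\]
Hence $\sum_{|\xi|\le R}V(\xi)\lesssim K^{-\delta/4}R^{d-\sigma}$ for $1\le R\le K/A$. For $R\ge K/A$ we use $W_{\sigma_1}\le W_\sigma$ and Lemma \ref{lem:high} with radius $AR\ge K$:
\[
\sum_{|\xi|\le R}V(\xi)\lesssim K^{2p+(2p+d)\delta-\beta(\sigma)}(\log K)^d\,R^{d-\sigma}.
\]
Both prefactors tend to $0$ as $K\to\infty$. By \eqref{eq:comp} and \eqref{eq:avg}, the stirring $u=\rd\ch$ has the required property for large $K$.
\end{proof}

\section{Regularization Estimate}\label{sec:reg}

We now recover the derivatives lost in Proposition \ref{prop:loss}. The essential point is that $C_*$ does not depend on $\eps$.

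\begin{proposition}\label{prop:reg}
Let $\sigma<\sigma_1<2$. There is $C_*$ such that, for every $\eps>0$, some stirring $u$ satisfies
\[
P_uW_\sigma\le C_*W_{\sigma_1}+\eps W_\sigma\quad\text{on }\Z^d\setminus\{0\}.
\]
\end{proposition}

Let $\mathcal W$ be the class of positive radial weights such that $r^\sigma W(r)$ is non-increasing and $r^{\sigma_1}W(r)$ is non-decreasing. It is invariant under dilations, and its elements satisfy
\begin{equation}\label{eq:W}
\frac{W(\eta)}{W(\xi)}\le\max\Big\{\Big(\frac{|\xi|}{|\eta|}\Big)^{\sigma},\Big(\frac{|\xi|}{|\eta|}\Big)^{\sigma_1}\Big\}.
\end{equation}

\subsection{One scale}

\begin{lemma}\label{lem:one}
Let $\gamma=\min\{\sigma,1\}$. There are a stirring $w$ and constants $R_0\ge1$, $C_1$ such that, for all $W\in\mathcal W$ and $\xi\in\R^d\setminus\{0\}$,
\[
\frac{P_wW(\xi)}{W(\xi)}\le\begin{cases}1/2,&|\xi|\ge R_0,\\ 1+C_1|\xi|^\gamma,&|\xi|<R_0.\end{cases}
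\]
\end{lemma}

\begin{proof}
Take $w=\rd\ch_{1,L}$. For $\theta\in\{\sigma,\sigma_1\}$ we have $W_\theta\le W_\theta1_{\{|\cdot|\ge1\}}+W_2$. Apply Lemma \ref{lem:high} and \eqref{eq:avg} to the first term, and \eqref{eq:basic} to the second. For $|\xi|\ge L$ this gives
\[
P_wW_\theta(\xi)\le CL^{2p-\beta(\theta)}(\log L)^d|\xi|^{-\theta}+C_L|\xi|^{-2},
\]
with $C$ independent of $L$. Fix $L$, and then $R_0\ge L$, so large that the right-hand side is at most $\frac14|\xi|^{-\theta}$ for $|\xi|\ge R_0$ and both values of $\theta$. The first case follows from \eqref{eq:W}.

For $1/2\le|\xi|<R_0$ the ratio is bounded, by \eqref{eq:basic} and \eqref{eq:W}. Let $|\xi|<1/2$, and let $\Phi=\mathrm{id}+F$ be the time-one map of $w$. The minors of $DF$ are divergences of periodic fields, so $\int\Lambda^pD\Phi=\Id$. Therefore
\[
\widehat\Phi(\xi,\xi)=\int e^{-i\xi\cdot F}\Lambda^pD\Phi\,dx=\Id+O_w(|\xi|),
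\]
and $t_w(\xi,\xi)\le1+C_w|\xi|$. Every other $\eta\in\xi+\Z^d$ has $|\eta|>1/2$, hence $W(\eta)\le(2|\xi|)^\sigma W(\xi)$. Since $P_wW_0\le C_w$, the second case follows.
\end{proof}

\subsection{Superposition of scales}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
The stirring $w_j(t,x)=2^{-j}w(t,2^jx)$ satisfies
\[
P_{w_j}W(\xi)=\big(P_w[W(2^j\cdot)]\big)(2^{-j}\xi).
\]
Let $\bar w$ be $w_j$, with $j$ chosen independently and uniformly in $\{0,\dots,N-1\}$. Then $P_{\bar w}W\le\frac1N\sum_jP_{w_j}W$.

Let $W\in\mathcal W$ and $|\xi|\ge1$, and put $\ell(\xi)=\min\{|\xi|,2^N\}$. At least $\log_2\ell(\xi)-\log_2R_0$ indices $j$ satisfy $2^{-j}|\xi|\ge R_0$. Over the other indices, the errors $C_1(2^{-j}|\xi|)^\gamma$ form a geometric series with bounded sum. Lemma \ref{lem:one} yields, with $C_2$ independent of $N$, $W$ and $\xi$,
\begin{equation}\label{eq:gain}
\frac{P_{\bar w}W(\xi)}{W(\xi)}\le1+\frac{C_2}N-\frac{\log_2\ell(\xi)}{2N}\le e^{C_2/N}\,\ell(\xi)^{-1/(2N)} .
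\end{equation}
The weights $V_i=W_\sigma\,\ell^{-i(\sigma_1-\sigma)/(4N)}$, $0\le i\le4N$, belong to $\mathcal W$. As $\sigma_1-\sigma<2$, \eqref{eq:gain} gives $P_{\bar w}V_i\le e^{C_2/N}V_{i+1}$ on $\Z^d\setminus\{0\}$ for $i<4N$. If $u$ consists of $4N$ independent copies of $\bar w$, then
\[
P_uW_\sigma\le e^{4C_2}V_{4N}\le e^{4C_2}\big(W_{\sigma_1}+2^{-N(\sigma_1-\sigma)}W_\sigma\big).
\]
Take $C_*=e^{4C_2}$ and $N$ large.
\end{proof}

\section{Proof of Mixing and Energy Decay}\label{sec:mix}

In this section all frequencies are integer vectors. We first construct, under Hypothesis \ref{hp}, a stirring $u^0$ with $P_{u^0}W_{2s}\le\frac14W_{2s}$. By \eqref{eq:diag}, its time-one map then satisfies
\begin{equation}\label{eq:ideal}
\E\|\Phi_*B\|_{-s}^2\le\tfrac14\|B\|_{-s}^2 .
\end{equation}

\subsection{Degrees below the threshold}\label{sec:below}
Assume \eqref{eq:range}. Take $\sigma_1$ from Proposition \ref{prop:loss}, and then $C_*$ from Proposition \ref{prop:reg}. Choose $u'$ with $P_{u'}W_{\sigma_1}\le(8C_*)^{-1}W_\sigma$. With $C_{u'}$ as in \eqref{eq:basic}, choose $u''$ with $P_{u''}W_\sigma\le C_*W_{\sigma_1}+(8C_{u'})^{-1}W_\sigma$. For $u^0=u'u''$,
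\begin{equation}\label{eq:quarter}
P_{u^0}W_\sigma\le P_{u'}P_{u''}W_\sigma\le\tfrac14W_\sigma .
\end{equation}

\subsection{Degrees above the threshold}
Keep $p$ and $\sigma$ as in \eqref{eq:range}. We treat the degree $p'=d-1-p$, marking its objects with a prime. This covers the remaining cases of Hypothesis \ref{hp}.

For exact fields $B=\Div\Psi$ of degree $p$ and $B'$ of degree $p'$, the helicity pairing is $\mathcal H(B,B')=\int\Psi\wedge B'$. It does not depend on the choice of $\Psi$. Since $\det D\Phi=1$, it satisfies $\mathcal H(\Phi_*B,B')=\mathcal H(B,\Phi_*^{-1}B')$. By \eqref{eq:pot},
\[
\mathcal H(v\mathrm e_\xi,v'\mathrm e_{-\xi})=-i|\xi|^{-2}\,\xi\wedge v\wedge v',
\]
which is $|\xi|^{-1}$ times an isometric duality between $Z_\xi$ and $Z'_\xi$. Testing with $B=v\mathrm e_\xi$ and $B'=v'\mathrm e_{-\eta}$ gives
\[
|\eta|^{-1}\big\|\widehat\Phi(\eta,\xi)|_{Z_\xi}\big\|=|\xi|^{-1}\big\|\widehat{\Phi^{-1}}{}'(-\xi,-\eta)|_{Z'_\eta}\big\| .
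\]
The signs can be removed by complex conjugation. For any stirring $w$, the reversed stirring $\check w(t)=-w(1-t)$ has the inverse time-one map, so
\begin{equation}\label{eq:dual}
t'_{\check w}(\xi,\eta)\lesssim|\xi|^2|\eta|^{-2}\,t_w(\eta,\xi).
\end{equation}

Let $u^0$ satisfy \eqref{eq:quarter}. By \eqref{eq:basic} and H\"older's inequality, there is $\nu>0$ such that $P_{u^0}W_\theta\le\frac12W_\theta$ for $\theta=\sigma\pm\nu\in(0,2)$. Let $w$ consist of $n$ copies of $u^0$ followed by $\rd$. Lemma \ref{lem:rand} gives $t_\rd(\eta,\zeta)\lesssim|\eta|^{\theta-d}|\zeta|^{-\theta}$. By \eqref{eq:comp},
\[
t_w(\eta,\xi)\lesssim2^{-n}|\eta|^{\theta-d}|\xi|^{-\theta},\qquad\theta=\sigma\pm\nu .
\]
Together with \eqref{eq:dual}, this yields
\[
P'_{\check w}W_{d+2-\sigma}(\eta)\lesssim2^{-n}\,W_{d+2-\sigma}(\eta)\sum_\xi|\xi|^{-d}\min\Big\{\frac{|\xi|}{|\eta|},\frac{|\eta|}{|\xi|}\Big\}^\nu .
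\]
The last sum is bounded independently of $\eta$. For large $n$, the stirring $\check w$ therefore satisfies \eqref{eq:ideal} in degree $p'$, with $2s=d+2-\sigma$.

\subsection{Resistivity and perturbations}
Let $u^0$ satisfy \eqref{eq:ideal}, and note that $0<s\le d$. For $T\in(0,1]$ let $u(t)=T^{-1}u^0(t/T)$, extended by zero to $[0,1]$, and let $\phi_t$ be its flow. Neither $\tn u$, nor $\phi_1$, nor the set of maps $\{\phi_t\}$ depends on $T$. Constants below may depend on $u^0$, but not on $T$ or $\eps_0$. By Jensen's inequality, \eqref{eq:nbhd} implies
\begin{equation}\label{eq:mom}
\E e^{C\tn{U-u}}\le2^{C\eps_0}\qquad\text{whenever }C\eps_0\le1 .
\end{equation}

\begin{proof}[Proof of \eqref{eq:mix}]
By independence it suffices to treat $n=1$. By \eqref{eq:en1} and \eqref{eq:mom}, there is $\kappa_1$, independent of $T$ and of small $\eps_0$, such that the estimate holds for $\kappa\ge\kappa_1$.

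Let $\kappa\le\kappa_1$. We use the standard stochastic representation of \eqref{eq:ind}; see \cite{CI}. Let $\mathsf B$ be an independent Brownian motion in $\R^d$, and let $X_t$ be the flow of $dX=U(t,X)\,dt+\sqrt{2\kappa}\,d\mathsf B$. Then $S_1^\kappa B=\E_{\mathsf B}(X_1)_*B$. The maps $Y_t=X_t-\sqrt{2\kappa}\,\mathsf B_t$ form the flow of $\tilde U(t,x)=U(t,x+\sqrt{2\kappa}\,\mathsf B_t)$. Translations preserve Sobolev norms, so
\[
\E\|S_1^\kappa B\|_{-s}^2\le\E\|(Y_1)_*B\|_{-s}^2 .
\]
Since $u$ vanishes after time $T$,
\[
\tn{\tilde U-u}\le D:=\tn{U-u}+C\sqrt{\kappa_1}\,\sup_{t\le T}|\mathsf B_t| .
\]
Write $Y_1=\Xi_1\circ\phi_1$, where $\Xi_t=\phi_1\circ\phi_t^{-1}\circ Y_t\circ\phi_1^{-1}$. Differentiating in $t$ shows that $\Xi_t$ is the flow of the divergence-free field $(\phi_1\circ\phi_t^{-1})_*(\tilde U-u)(t)$. This field has $\tn\cdot$-norm at most $CD$. Apply \eqref{eq:en1} with zero resistivity to $\Xi_1$ and to $\phi_1$, and use \eqref{eq:ideal}:
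\[
\E\|S_1^\kappa B\|_{-s}^2\le\E\big[e^{CD}\|(\phi_1)_*B\|_{-s}^2\big]\le\Big(\frac14+C\,\E\big[e^{CD}-1\big]\Big)\|B\|_{-s}^2 .
\]
By \eqref{eq:mom} and the independence of $\mathsf B$, $\E e^{CD}\to1$ as $\eps_0,T\to0$, uniformly in $U$. Fix $\eps_0$ and $T$ so that the last factor in brackets is at most $1/2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:decay}]
Sum \eqref{eq:mix} over an orthonormal basis of $\dot H^d$ made of Fourier modes. This bounds a Hilbert--Schmidt norm, and gives
\[
\E\|S_{n-2}^\kappa\|^2_{\dot H^d\to\dot H^{-s}}\lesssim2^{-n}\sum_\xi|\xi|^{-2d-2s}\lesssim2^{-n}.
\]
Factor $S_n^\kappa$ as $\dot H^0\to\dot H^d\to\dot H^{-s}\subset\dot H^{-d}\to\dot H^0$, using the first block, the next $n-2$ blocks and the last block. The three factors are independent. Bounding the outer ones by \eqref{eq:en2} and \eqref{eq:mom} gives \eqref{eq:decay}. The almost sure statement follows from Markov's inequality and the Borel--Cantelli lemma.
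\end{proof}

\section{Proof of Chaos and of the Obstruction}\label{sec:obs}

Both remaining statements come from testing with rapidly oscillating fields.

\begin{lemma}\label{lem:wkb}
Let $s\in\R$, and let $\Phi$ be a random smooth volume-preserving diffeomorphism with $\E\|\Phi_*B\|_{-s}^2\le\Theta\|B\|_{-s}^2$ for all $B\in\dot H^{-s}$. Then, for all $\xi\in\R^d\setminus\{0\}$ and $v\in Z_\xi$,
\[
\E\int_{\T^d}|\Lambda^pD\Phi\,v|^2\,|D\Phi^{-\top}\xi|^{-2s}\,dx\le\Theta|v|^2|\xi|^{-2s}.
\]
\end{lemma}

\begin{proof}
Let first $\xi\in\Z^d$. For $N\in\mathbb N$ we have $\Phi_*(v\mathrm e_{N\xi})=fe^{iN\varphi}$, where $f=(\Lambda^pD\Phi\,v)\circ\Phi^{-1}$ and $\nabla\varphi=(D\Phi^{-\top}\xi)\circ\Phi^{-1}$ never vanishes. The asymptotic expansion of a pseudodifferential operator on an oscillating function \cite{Hor} gives
\[
(-\Delta)^{-s}(fe^{iN\varphi})=N^{-2s}\big(|\nabla\varphi|^{-2s}f+o(1)\big)e^{iN\varphi},
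\]
uniformly in $x$. Thus $N^{2s}\|\Phi_*(v\mathrm e_{N\xi})\|_{-s}^2$ converges to the integral in the statement, and we apply Fatou's lemma. General $\xi$ follow by homogeneity, density of rational directions, and Fatou's lemma again.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lyap}]
For $M\in SL_d(\R)$ we have $\|M^{-1}\|\le\|M\|^{d-1}$. For unit $\xi,v$ and $s>0$ it follows that $|\Lambda^pMv|^2|M^{-\top}\xi|^{-2s}\ge\|M\|^{-2(d-1)(p+s)}$. Apply Lemma \ref{lem:wkb} to $\Phi_n$ with $\Theta=2^{-n}$, and then Jensen's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:obs}]
Let $d=2p+1$. Sum the inequality of Lemma \ref{lem:wkb} over an orthonormal basis of $Z_\xi$, and integrate in $\xi$. It then suffices to show that, for every $M\in SL_d(\R)$,
\begin{equation}\label{eq:crit}
\int_{1/2\le|\xi|\le\sqrt d}\big\|\Lambda^pM|_{Z_\xi}\big\|^2\,|M^{-\top}\xi|^{-2s}\,d\xi\gtrsim1 .
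\end{equation}
We restrict the integral to frequencies whose length is roughly unchanged, as Zeldovich, Ruzmaikin, Molchanov and Sokoloff \cite{ZRMS} did for linear flows in three dimensions.

By rotation invariance, let $M=\operatorname{diag}(\alpha_1,\dots,\alpha_d)$ with $\alpha_1\ge\dots\ge\alpha_d>0$. Put $\mu_j=\min\{1,\alpha_j\}$. Since $\alpha_1\ge1\ge\alpha_d$, both $|\xi|$ and $|M^{-\top}\xi|$ lie in $[1/2,\sqrt d]$ on the box $\prod_j[\mu_j/2,\mu_j]$. The $p$-vector $v=\iota_\xi(e_1\wedge\dots\wedge e_{p+1})$ belongs to $Z_\xi$ and has norm at most $\sqrt d$. Its component along $e_1\wedge\dots\wedge e_p$ is $\pm\xi_{p+1}$. The left-hand side of \eqref{eq:crit} is therefore at least a constant times
\[
\Pi=(\alpha_1\cdots\alpha_p\,\mu_{p+1})^2\prod_{j=1}^d\mu_j .
\]
If $\alpha_{p+1}\ge1$, then $\mu_{p+1}=1$ and
\[
\prod_{j=1}^d\mu_j^{-1}=\prod_{j=1}^{2p}\max\{1,\alpha_j\}\le(\alpha_1\cdots\alpha_p)^2 .
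\]
If $\alpha_{p+1}<1$, then $\mu_1=1$ and $\mu_j\ge\mu_{j+p}=\alpha_{j+p}$ for $2\le j\le p+1$, so
\[
\prod_{j=1}^d\mu_j\ge(\alpha_{p+2}\cdots\alpha_d)^2=(\alpha_1\cdots\alpha_{p+1})^{-2}.
\]
In both cases $\Pi\ge1$. This proves \eqref{eq:crit} and finishes the proof of Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Auxiliary Lemmas}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Let $|m|\le d$. For nonzero $\xi,\eta\in\Z^d$,
\[
|\eta|^m\lesssim(1+|\eta-\xi|)^{d}|\xi|^m,\qquad
\big||\eta|^m-|\xi|^m\big|\,|\xi|\lesssim(1+|\eta-\xi|)^{d+1}|\xi|^m .
\]
Also $\sum_{k\in\Z^d}(1+|k|)^{d+1}|\widehat U(k)|\lesssim\|U\|_{C^{2d+2}}$. By Young's inequality, the first estimate controls the stretching term in $H^m$. The second controls the commutator of $(-\Delta)^{m/2}$ with the antisymmetric operator $U\cdot\nabla$. Hence
\[
\frac d{dt}\|B\|_m^2+2\kappa\|B\|_{m+1}^2\le C\|U\|_{C^{2d+2}}\|B\|_m^2 .
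\]
Since $\|B\|_{m+1}\ge\|B\|_m$, this gives \eqref{eq:en1}.

Put $y_m(t)=\|B(t)\|_m^2\exp(-C\int_0^t\|U\|_{C^{2d+2}})$. These functions are non-increasing, and $y_m'+2\kappa y_{m+1}\le0$. Therefore $y_{m+1}(t+1/d)\le\frac d{2\kappa}y_m(t)$ for $-d\le m\le d-1$. Iterating $d$ times gives \eqref{eq:en2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rand}]
Let $\mathcal K=\{e_i\}\cup\{e_i+e_j:i<j\}$. Let $X_1,\dots,X_r$ be the divergence-free fields $b\cos(k\cdot x)$ and $b\sin(k\cdot x)$, where $k\in\mathcal K$ and $b$ runs over an orthonormal basis of $k^\perp$. No two elements of $\mathcal K$ are parallel. Hence the projection $\pi_k\eta$ of $\eta$ onto $k^\perp$ satisfies $|\pi_k\eta|\gtrsim|\eta|$ for all but at most one $k$. The set $\mathcal K$ still generates $\Z^d$ after any one element is removed. Consequently
\[
\sum_l|\eta\cdot(X_l(x)-X_l(y))|^2=\sum_{k\in\mathcal K}|\pi_k\eta|^2\,|e^{ik\cdot(x-y)}-1|^2\gtrsim\lambda^2,
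\]
where $\lambda=|\eta|\operatorname{dist}_{\T^d}(x,y)$.

For $z\in\R^r$ let $\Phi^z$ be the time-one map of $\sum_lz_lX_l$. Its derivatives in $z$ are smooth and periodic in $x$, and $\partial_{z_l}\Phi^z=X_l+O(|z|)$ in $C^1$. On a small fixed ball in $\R^r$, the phase $z\mapsto\eta\cdot(\Phi^z(x)-\Phi^z(y))$ thus has gradient $\gtrsim\lambda$, and all its derivatives of positive order are $O(\lambda)$. Let $\rd$ have time-one map $\Phi^z$, where $z$ has a smooth density compactly supported in that ball.

Write $\E\|\widehat\Phi(\eta,\xi)\|_{\mathrm{HS}}^2$ as an integral in $(x,y,z)$ and integrate by parts $d+1$ times in $z$:
\[
t_\rd(\eta,\xi)\lesssim\iint\big(1+|\eta|\operatorname{dist}_{\T^d}(x,y)\big)^{-d-1}dx\,dy\lesssim(1+|\eta|)^{-d}.
\]
This proves the lemma when $|\xi|\le C(1+|\eta|)$. Otherwise, for $C$ large, the phase $\xi\cdot x-\eta\cdot\Phi^z(x)$ has $x$-gradient at least $|\xi|/2$ in norm, and derivatives $O(|\xi|)$. Integration by parts in $x$ then gives $\|\widehat\Phi(\eta,\xi)\|\lesssim|\xi|^{-d}$.
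\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:1d}]
The function $\psi'e^{-i\lambda\psi}$ is the derivative of a periodic function, so $b_0=0$. Differentiating $e^{-i\lambda\psi}$ gives $\lambda b_m=-ma_m$. With Parseval's identity, this proves the second bound in \eqref{eq:H-1}.

The function $\psi$ is affine with slope $\pm1$ on each of the two arcs. The integral of $e^{-i\lambda\psi}$ over any subinterval of $[0,2\pi]$ is therefore $O((1+|\lambda|)^{-1}+L^{-d})$. The same bound holds for $a_0$, and uniformly for a primitive of $e^{-i\lambda\psi}-a_0$. This primitive has Fourier coefficients $a_m/(im)$ for $m\neq0$, and Parseval's identity gives the first bound in \eqref{eq:H-1}.

For \eqref{eq:window}, split $e^{-i\tau\lambda\psi}$ and $\psi'e^{-i\tau\lambda\psi}$ into their restrictions to the two arcs and to the remaining set. The last part contributes $O(L^{-d})$ by Parseval's identity. The $m$-th coefficient of the restriction to an arc is $O(\min\{1,|m\pm\tau\lambda|^{-1}\})$, and the square of this quantity has mean $O(1/|\lambda|)$. The bound by a constant follows from Parseval's identity.
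\end{proof}

\end{document}
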